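# The energy principle for viscous compressible capillary fluids, and the Rayleigh–Taylor problem at critical surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lagrange–Dirichlet theorem and its converse for immiscible viscous compressible fluids with free surfaces and surface tension. For analytic pressure laws and external potentials, an equilibrium is nonlinearly stable if and only if it locally minimizes the potential energy at fixed masses. The equilibrium may be curved and non-isolated, and nothing is assumed about its second variation.

We apply this to the critical surface tension case left open by Jang, Tice and Wang. Stability is decided by an explicit coefficient, and both signs occur. In the stable case the sharp decay rate is $t^{-1/2}$, and just below the threshold the Rayleigh–Taylor instability saturates at small amplitude. Their other open case, equal densities without surface tension, is unstable whenever the two sound speeds differ.

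## 1. Introduction

### 1.1. The problem

Finitely many barotropic fluids fill connected domains $\Omega_j(t)$ in $\mathbb R^3$ or $\mathbb T^2\times\mathbb R$. With the interfaces between them, they form a bounded connected region $D(t)$. The boundary of $\Omega(t)=\bigcup\Omega_j(t)$ consists of pairwise disjoint closed surfaces: a fixed, smooth, nonempty wall $S\subset\partial D(t)$, and the free surfaces $\Gamma(t)$.

Each component of $\Gamma(t)$ separates two fluids, or a fluid from an atmosphere. Its normal $n$ points from the minus side to the plus side, and $[\![f]\!]=f_+-f_-$. The atmosphere is always on the plus side. We subtract its constant pressure from all pressure laws, so that it carries no stress. The equations are
$$
\begin{gathered}
\rho_t+\operatorname{div}(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)+\nabla P(\rho)-\operatorname{div}\mathbb Su=-\rho\nabla\Phi\quad\text{in }\Omega(t),\\
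[\![PI-\mathbb Su]\!]n=\sigma\mathcal Hn\quad\text{on }\Gamma(t).
\end{gathered}\tag{1}
$$
The velocity is continuous, vanishes on $S$, and transports $\Gamma(t)$. Here $\mathcal H=-\operatorname{div}_\Gamma n$ and
$$\mathbb Su=\mu\big(\nabla u+\nabla u^T-\tfrac23(\operatorname{div}u)I\big)+\mu'(\operatorname{div}u)I .$$
Each fluid has its own constants $\mu>0$, $\mu'\ge0$ and its own smooth pressure law with $P'>0$. The potential $\Phi$ is smooth. Each component of $\Gamma$ has its own constant $\sigma$, which is positive except in Theorem 4.

Choose $e(\rho)$ with $\rho e'-e=P$, and put
$$V=\int_{\Omega(t)}(e(\rho)+\rho\Phi)+\int_{\Gamma(t)}\sigma+\text{const},\qquad E=V+\tfrac12\int_{\Omega(t)}\rho|u|^2 .$$
The mass of each fluid is conserved, and
$$\frac{dE}{dt}=-\int_{\Omega(t)}\mathbb Su:\nabla u. \tag{2}$$

Fix a smooth equilibrium $(\bar\rho,0,\Gamma)$ with $\inf\bar\rho>0$. Write $\bar P=P(\bar\rho)$, and normalize $V$ to vanish there. Nearby surfaces have the form $\Gamma_\eta=\{x+\eta(x)n(x):x\in\Gamma\}$. After pulling back to the equilibrium domain (§2), a nearby state is a triple
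$$U=(p,u,\eta)\in X=H^2(\Omega)\times H^2(\Omega)\times H^3(\Gamma),\qquad p=P(\rho)-\bar P .$$
As in [2], **all states have the same masses as the equilibrium**. A state is *admissible* if $u$ is continuous, $u|_S=0$, and the stress condition in (1) holds. The equilibrium is a *local minimizer* if $V\ge0$ for all states near $0$ in $X$.

The *two-layer problem* of [1–3] is the following case. The torus has periods $2\pi L_1\ge 2\pi L_2$, the potential is $\Phi=gx_3$, and the equilibrium layers are $-\ell_-<x_3<0$ and $0<x_3<\ell_+$. There is a wall below and an atmosphere above. We write $\sigma_+,\eta_+$ for the top surface and $\sigma_-,\eta_-$ for the interface. Jumps of $\bar\rho$ and its derivatives are taken at the interface.

### 1.2. Previous results

Let $k_0=1/L_1$ and $\sigma_c=g[\![\bar\rho]\!]/k_0^2$. Building on the linear theory of Guo and Tice [4], Jang, Tice and Wang proved that the two-layer equilibrium with $[\![\bar\rho]\!]>0$ and $\sigma_+>0$ is stable for $\sigma_->\sigma_c$ [2] and unstable for $\sigma_-<\sigma_c$ [1]. See [5] for further instability results.

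Two entries of their stability table are undecided:

- $\sigma_-=\sigma_c>0$, of which they write that "it is not clear to us what the stability of the system should be";
- $\sigma_\pm=0$ with $[\![\bar\rho]\!]=0$.

The same threshold governs incompressible fluids [6]. For incompressible fluids in a circular cylinder, Wilke [7] found bifurcating equilibria that are subcritical and unstable.

For curved equilibria, Solonnikov proved stability of capillary liquids when the second variation is positive, and instability when it takes negative values [8, 9]. Nondegenerate manifolds of equilibria are treated in [10]. Stability of energy minimizers is known for some diffuse-interface models [11, 12], which have no free boundary. To my knowledge, no necessary and sufficient criterion covering degenerate equilibria was known for (1), and the two entries above have remained open.

### 1.3. New results

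**Theorem 1 (energy principle).** *Let the pressure laws and $\Phi$ be real analytic. A smooth equilibrium is stable in $X$ if and only if it is a local minimizer. More precisely:*

*(a) If it is a local minimizer, there is $\vartheta\in(0,\frac12]$ with the following property. Every small admissible $U_0$ gives a global solution with $\|U(t)\|_X\le C\|U_0\|_X^{2\vartheta}$. This solution converges in $X$ to an equilibrium, at rate $O(t^{-\vartheta/(1-2\vartheta)})$, or exponentially if $\vartheta=\frac12$.*

*(b) Otherwise there is a solution on $(-\infty,0]$ with $\|U(t)\|_X\to0$ as $t\to-\infty$ and $\eta(0)\ne0$. Thus data arbitrarily small in $X$ produce a displacement of fixed size in $L^2(\Gamma)$.*

In particular, stability never depends on the viscosities.

For the two-layer problem with $[\![\bar\rho]\!]>0$, let primes on $\bar\rho$ denote $d/dx_3$, and define
$$
\begin{aligned}
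\kappa_1&=2[\![\bar\rho'^2/\bar\rho]\!]-[\![\bar\rho'']\!]-\frac{[\![\bar\rho']\!]^2}{3[\![\bar\rho]\!]}-3k_0^2[\![\bar\rho]\!],\\
\kappa_2&=4[\![\bar\rho'^2/\bar\rho]\!]-3[\![\bar\rho'']\!]-\frac{13[\![\bar\rho']\!]^2}{3[\![\bar\rho]\!]}-5k_0^2[\![\bar\rho]\!].
\end{aligned}
$$
Put $\kappa=\kappa_1$ if $L_1>L_2$, and $\kappa=\min(\kappa_1,\kappa_2)$ if $L_1=L_2$.

**Theorem 2 (critical surface tension).** *Let the pressure laws be smooth, $\sigma_+>0$ and $\sigma_-=\sigma_c>0$. Assume $\kappa_1\neq0$, and also $\kappa_2\ne0$ if $L_1=L_2$.*

*(a) If $\kappa>0$, the flat state is stable, and small data give $\|U(t)\|_X\le C(1+t)^{-1/2}$. Each such solution either decays exponentially or satisfies $\|\eta_-(t)\|_{L^2}\asymp t^{-1/2}$ as $t\to\infty$. The latter holds on an open set of admissible data accumulating at $0$.*

*(b) If $\kappa<0$, the flat state is unstable as in Theorem 1(b), and the escape time has order $\iota^{-2}$. That is, all solutions with $\|U_0\|_X\le\iota$ remain $O(\iota)$ until time $c\iota^{-2}$, and some reach $\|\eta_-\|_{L^2}\ge c$ by time $C\iota^{-2}$.*

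For analytic pressure laws, the excluded borderline values are covered by Theorem 1.

**Theorem 3 (saturation).** *Let the pressure laws be analytic, $\sigma_+>0$, $\kappa>0$ and $\sigma_-=\sigma_c-\epsilon$. There is $\epsilon_0>0$ such that, for $0<\epsilon\le\epsilon_0$, every admissible $U_0$ with $\|U_0\|_X\le\epsilon_0$ gives a global solution. It satisfies*
$$\|U(t)\|_X\le C(\|U_0\|_X+\epsilon)^{1/2}$$
*and converges in $X$ to an equilibrium. The limit is either flat or has amplitude $\asymp\sqrt\epsilon$. It is not flat if $E(0)<0$, and such data accumulate at $0$. If $L_1>L_2$, a non-flat limit is, up to translation,*
$$\eta_-=\Big(\frac{8k_0^2\epsilon}{g\kappa_1}\Big)^{1/2}\cos k_0x_1+O(\epsilon).$$

**Theorem 4 (equal densities).** *Let $\sigma_\pm=0$, $[\![\bar\rho]\!]=0$ and $P_+'(\bar\rho(0))\ne P_-'(\bar\rho(0))$. There is $\delta>0$ with the following property. There are smooth data, compatible to any prescribed order and arbitrarily small in any prescribed Sobolev norm, for which no solution satisfies $\|U(t)\|_X\le\delta$ for all $t\ge0$.*

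**Both signs of $\kappa$ occur.** Take absolute pressures $K_\pm\rho^\alpha$ with $\alpha\ge1$. Let $p_*$ be the absolute pressure at the interface and $\rho_\pm$ the densities there. At the interface $\bar\rho'=-g\bar\rho^2/(\alpha p_*)$ and $\bar\rho''=(2-\alpha)\bar\rho'^2/\bar\rho$, so
$$
\begin{aligned}
\frac{\kappa_1}{[\![\bar\rho]\!]}&=\frac{g^2}{\alpha^2p_*^2}\Big[\alpha(\rho_+^2+\rho_+\rho_-+\rho_-^2)-\tfrac13(\rho_++\rho_-)^2\Big]-3k_0^2,\\
\frac{\kappa_2}{[\![\bar\rho]\!]}&=\frac{g^2}{\alpha^2p_*^2}\Big[(3\alpha-2)(\rho_+^2+\rho_+\rho_-+\rho_-^2)-\tfrac{13}3(\rho_++\rho_-)^2\Big]-5k_0^2 .
\end{aligned}
$$
The first bracket is positive. A non-square cell is therefore stable at threshold when $L_1$ exceeds an explicit length, and unstable when $L_1$ is smaller. A square cell is unstable for all $\alpha\le19/9$. For constant densities only the negative last terms remain, so the stability in Theorem 2 and the saturation in Theorem 3 are effects of compressibility.

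**Method.** The use of gradient inequalities comes from Łojasiewicz and Simon [13, 14]; see [15, 16] for finite-dimensional analogues of Theorem 1. System (1) is not a gradient flow, its dissipation sees only $u$, and it does not smooth the density. Two estimates overcome this.

- Proposition 4.1 controls the $X$-norm by the energy norm, uniformly in time. It adapts the density damping of Matsumura and Nishida [17].
- Proposition 6.1 shows that the energy dissipated in one unit of time controls the gradient of the potential energy.

We also prove local well-posedness near an arbitrary curved equilibrium.

## 2. The equations on a fixed domain

We write $\|\cdot\|_s$ for the norm of $H^s(\Omega)$, taken fluid by fluid, or of $H^s(\Gamma)$. Set
$$X_k=H^k\times H^k\times H^{k+1},\qquad Y_k=H^k\times H^{k+1}\times H^{k+3/2},\qquad X=X_2,\quad Y=Y_2 .$$
Velocities lie in $\mathbb V=\{v\in H^1(D)^3:v|_S=0\}$. Let $\mathbb W^k\subset\mathbb V^*$ consist of the functionals $v\mapsto\int_\Omega f\cdot v+\int_\Gamma h\cdot v$, with norm $\|f\|_k+\|h\|_{k+1/2}$. Define
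$$\langle Au,v\rangle=\int_\Omega\mathbb Su:\nabla v,\qquad\langle\operatorname{grad}p,v\rangle=-\int_\Omega p\operatorname{div}v,\qquad \tau v=v\cdot n|_\Gamma,$$
$$\Lambda=(1-\Delta_\Gamma)^{1/2},\qquad B=\sigma\Lambda^2,\qquad\beta=\bar\rho P'(\bar\rho),\qquad\nu=\tfrac43\mu+\mu' .$$

We use four standard facts.

- **Korn's inequality.** $\langle Av,v\rangle\gtrsim\|v\|_1^2$ on $\mathbb V$. This follows by compactness from the trace-free Korn inequality [18], since a conformal Killing field vanishing on a surface is zero.
- **Elliptic regularity.** $A^{-1}:\mathbb W^k\to H^{k+2}(\Omega)$ is bounded for $k\geq 0$. The same holds for the coercive problem defined by $A$ on $\ker\tau$. Both follow by tangential difference quotients, as in [19, Ch. 4].
- **Nečas' inequalities** [20, Ch. IV]. On each $\Omega_j$, $\|q\|_0\lesssim\|\nabla q\|_{H^{-1}}+\|q\|_{H^{-1}}$ and $\inf_{c\in\mathbb R}\|q-c\|_0\lesssim\|\nabla q\|_{H^{-1}}$.
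- **Transport.** If $w\in L^1H^3$ is tangent to $\partial\Omega$, then $p_t+w\cdot\nabla p=r$ is uniquely solved along the flow of $w$. For $k=0,1,2$, one has $\|p\|_{CH^k}\lesssim e^{C\|w\|_{L^1H^3}}(\|p(0)\|_k+\|r\|_{L^1H^k})$, and the $L^2$ energy identity holds.

Fix $\chi\in C_c^\infty(\mathbb R)$ with small support and $\chi(0)=1$. In a collar of $\Gamma$ put
$$\mathcal E\phi(x+zn(x))=(\chi(z\Lambda)\phi)(x)\,n(x),$$
and extend by zero. By the spectral theorem, $\|\mathcal E\phi\|_{H^s(D)}\lesssim\|\phi\|_{s-1/2}$ for $s\ge0$.

We pull back by $\Theta=\mathrm{id}+\theta$, where $\theta=\mathcal E\eta$. Put $J=\det\nabla\Theta$, $m=\rho J$ and $\mathcal N=\operatorname{cof}(\nabla\Theta)n$. The vector $\mathcal N$ depends only on $(x,\eta,\nabla_\Gamma\eta)$. Define
$$R_3=\frac{u\cdot\mathcal N}{n\cdot\mathcal N}-\tau u,\qquad w=(\nabla\Theta)^{-1}\big(u-\mathcal E(\tau u+R_3)\big).$$
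For every $(u,\eta)$, the field $w$ is tangent to $\partial\Omega$.

A subscript $\Theta$ marks a pulled-back operator. The momentum equation and the stress condition say that, for all $v\in\mathbb V$,
$$\int m(u_t+w\cdot\nabla u)\cdot v+\int J\,\mathbb S_\Theta u:\nabla_\Theta v+\mathcal F(v)=0,\tag{3}$$
where
$$\mathcal F(v)=\int_\Omega\big(m(\nabla\Phi\circ\Theta)\cdot v-JP\operatorname{div}_\Theta v\big)-\int_\Gamma\sigma\mathcal H\mathcal N\cdot v .$$
Subtracting the equilibrium, we can write (1) as
$$
\begin{aligned}
p_t+w\cdot\nabla p&=R_1:=-\rho P'(\rho)\operatorname{div}_\Theta u-w\cdot\nabla\bar P,\\
mu_t+Au+\operatorname{grad}p+\tau^*B\eta&=R_2,\\
\eta_t-\tau u&=R_3 .
\end{aligned}\tag{4}
$$
Here $\langle R_2,v\rangle=\int F:\nabla v+\int f\cdot v+\int_\Gamma h\cdot v$, with
$$F=a\nabla u+ap+a,\quad f=\bar\rho\nabla\Phi-m\nabla\Phi\circ\Theta-mw\cdot\nabla u,\quad h=b\nabla_\Gamma^2\eta+b,\quad R_3=bu .$$
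The letter $a$ stands for various smooth tensor functions of $(x,\nabla\theta)$ that vanish when $\nabla\theta=0$. The letter $b$ stands for smooth tensor functions of $(x,\eta,\nabla_\Gamma\eta)$ that vanish when $(\eta,\nabla_\Gamma\eta)=0$.

A *solution* satisfies $U\in CX\cap L^2Y$ and $U_t\in L^2Y_0$ on compact time intervals. It obeys (2) and is admissible at every time. It is *small* if $\|U(t)\|_X\le\delta$ throughout, where $\delta$ is a sufficiently small constant. An equilibrium $(p_*,0,\eta_*)$ is *regular* if its $X$-norm is at most $\delta$ and $\|p_*\|_3+\|\eta_*\|_4\le1$.

**Lemma 2.1.** *Let $\|U\|_X,\|U'\|_X\le\delta$. Let a dot denote the difference between the values of a quantity at $U$ and at $U'$. Then, for $k=1,2$,*
$$\|w\|_k+\|R_1\|_{k-1}+\|R_3\|_{k-1/2}\lesssim\|u\|_k,\qquad \|w\|_3+\|R_1\|_2\lesssim\|u\|_3+\|u\|_2\|\eta\|_{7/2},\tag{5}$$
$$\|\dot m\|_0\lesssim\|\dot p\|_0+\|\dot\eta\|_{1/2},\qquad\|\dot w\|_1+\|\dot R_1\|_0\lesssim\|\dot u\|_1+\|\dot\eta\|_{3/2}+\|u\|_3\|\dot p\|_0,\tag{6}$$
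$$\|\dot R_2\|_{\mathbb V^*}+\|\dot R_3\|_{1/2}\lesssim\delta\|\dot U\|_{Y_0}+\|\dot p\|_0+\|\dot\eta\|_1,\qquad\|\dot R_2\|_{\mathbb W^0}\lesssim\|\dot U\|_X .\tag{7}$$
*If $U'$ is a regular equilibrium, then $\|w\|_3\lesssim\|\dot U\|_Y$ and*
$$\|R_1+\beta\operatorname{div}u\|_2+\|\dot R_2\|_{\mathbb W^1}+\|R_3\|_{5/2}\lesssim\delta\|\dot U\|_Y+\|\dot U\|_{Y_1}.\tag{8}$$

*Proof.* We use the trace theorem and the tame product estimate. We also use that $H^2(\Omega)$ multiplies $H^s(\Omega)$ for $0\le s\le2$, and that $H^r(\Gamma)$ multiplies $H^s(\Gamma)$ for $r>1$, $|s|\le r$. These rules give $\|a\|_2+\|b\|_2\lesssim\delta$, and for $0\le s\le2$,
$$\|\dot a\|_s\lesssim\|\dot\eta\|_{s+1/2},\qquad\|\dot b\|_s\lesssim\|\dot\eta\|_{s+1}.$$
Also $\|a\|_3+\|b\|_{5/2}\lesssim\|\eta\|_{7/2}$. Since $w,R_1,R_3$ are linear in $u$, (5) and (6) follow. The last term of (6) comes only from $\dot p\operatorname{div}_\Theta u$.

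For (7), use
$$\|a\nabla\dot u\|_0+\|\dot a\nabla u\|_0+\|b\nabla^2\dot\eta\|_{-1/2}+\|\dot b\nabla^2\eta\|_0+\|b\dot u\|_{1/2}+\|\dot bu\|_{1/2}\lesssim\delta\|\dot U\|_{Y_0}.$$
The difference of $mw\cdot\nabla u$ obeys the same bound in $L^{6/5}$. The remaining terms are $O(\|\dot p\|_0+\|\dot\eta\|_1)$ in $L^2$. Likewise $\|\dot F\|_1+\|\dot f\|_0+\|\dot h\|_{1/2}\lesssim\|\dot U\|_X$.

In (8) we have $\dot u=u$. The top-order terms are $a\nabla u$, $a\dot p$, $(\rho P'-\beta)\nabla u$, $b\nabla^2\dot\eta$ and $bu$. The first four are $O(\delta\|\dot U\|_Y)$ in the required norms. The last satisfies $\|bu\|_{5/2}\lesssim\delta\|u\|_3+\|u\|_2(1+\|\dot\eta\|_{7/2})$. All other terms are $O(\|\dot p\|_1+\|u\|_2+\|\dot\eta\|_{5/2})$. ∎

In particular, small solutions satisfy
$$\|p_t\|_0+\|m_t\|_0+\|\eta_t\|_{1/2}+\|\theta_t\|_1\lesssim\|u\|_1,\qquad\|\eta_t\|_{3/2}\lesssim\|u\|_2.\tag{9}$$

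## 3. Local well-posedness

**Lemma 3.1.** *On $[0,T]$, let $m\asymp1$ be bounded in $L^\infty H^2$, with $m_t$ small in $L^\infty L^2$. Let*
$$r_2\in L^2\mathbb W^1\cap H^1\mathbb V^*,\quad r_3\in L^2H^{5/2}\cap H^1H^{1/2},\quad u_0\in H^2\cap\mathbb V,\quad\eta_0\in H^3,$$
*and assume $r_2(0)-Au_0-\tau^*B\eta_0\in L^2(\Omega)$. Then*
$$mu_t+Au+\tau^*B\eta=r_2,\qquad\eta_t-\tau u=r_3$$
*has a unique solution in $H^1(\mathbb V\times H^{3/2})$ with these data. For $i=0,1$,*
$$\|\partial_t^i(u,\eta)\|_{L^\infty(L^2\times H^1)\cap L^2(H^1\times H^{3/2})}\lesssim\|\partial_t^i(u,\eta)(0)\|_{L^2\times H^1}+\|\partial_t^i(r_2,r_3)\|_{L^2(\mathbb V^*\times H^{1/2})},\tag{10}$$
*where initial time derivatives are computed from the equations. Moreover,*
$$\|(u,\eta)\|_{C(H^2\times H^3)\cap L^2(H^3\times H^{7/2})}\lesssim\|u_0\|_2+\|\eta_0\|_3+\|u_t\|_{L^2H^1}+\|(r_2,r_3)\|_{L^2(\mathbb W^1\times H^{5/2})}.\tag{11}$$
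*The constants do not depend on $T$.*

*Proof.* Testing with $u$ and with $v=\mathcal E\Lambda\eta$ gives
$$\tfrac12\tfrac d{dt}\Big(\int m|u|^2+\langle B\eta,\eta\rangle\Big)+\langle Au,u\rangle=\tfrac12\int m_t|u|^2+\langle r_2,u\rangle+\langle B\eta,r_3\rangle,$$
$$\tfrac d{dt}\int mu\cdot v+\langle B\eta,\Lambda\eta\rangle=\int(m_tu\cdot v+mu\cdot v_t)+\langle r_2-Au,v\rangle .$$
We have $\|v\|_0\lesssim\|\eta\|_{1/2}$, $\|v\|_1\lesssim\|\eta\|_{3/2}$ and $\|v_t\|_0\lesssim\|u\|_1+\|r_3\|_{1/2}$. Also $\|m_tu\|_{\mathbb V^*}\lesssim\|m_t\|_0\|u\|_1$. Adding a small multiple of the second identity to the first proves (10) for $i=0$, and uniqueness.

For existence, let $\pi_N$ be the spectral projection onto $\{\Lambda\le N\}$. Choose increasing finite-dimensional spaces $\mathbb V_N\supset\mathcal E\pi_NL^2$ with dense union in $\mathbb V$. Seek $u_N\in u_0+\mathbb V_N$ and $\eta_N\in\eta_0+\pi_NL^2$ with initial values $(u_0,\eta_0)$. Impose the first equation against $\mathbb V_N$, and $\partial_t\eta_N=\pi_N(\tau u_N+r_3)$.

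The time derivatives lie in $\mathbb V_N\times\pi_NL^2$, so both test functions above may be used in the differentiated system. Its extra term $m_t\partial_tu_N$ is absorbed as before. Compatibility bounds $\partial_tu_N(0)$ in $L^2$. We obtain (10) for $i=1$ uniformly in $N$, and pass to a weak limit.

For regularity, let $\mathcal K=\tau A^{-1}\tau^*$. It is a positive symmetric isomorphism $H^{-1/2}\to H^{1/2}$. Its inverse is found by minimizing $\langle Au,u\rangle$ with $\tau u$ prescribed. By elliptic regularity for both problems and interpolation, $\mathcal K:H^s\to H^{s+1}$ is an isomorphism for all $s\ge-\frac12$.

Hence $\mathcal KB$ is positive and self-adjoint on $(H^1,\langle B\cdot,\cdot\rangle)$, and the domain of its $s$-th power is $H^{1+s}$. Now
$$\eta_t+\mathcal KB\eta=\tau A^{-1}(r_2-mu_t)+r_3\in L^2H^{5/2}.$$
The spectral theorem gives the bound for $\eta$ in (11). Elliptic regularity then gives $u\in L^2H^3$. Finally, $L^2H^3\cap H^1H^1\subset CH^2$, with
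$$\|u(t)\|_2^2\lesssim\|u(s)\|_2^2+\int_s^t\|u\|_3\|u_t\|_1 .\tag{12}$$
This proves (11). ∎

**Proposition 3.2.** *There is $\delta_1>0$ such that each admissible $U_0$ with $\|U_0\|_X\le\delta_1$ gives a unique solution on $[0,1]$. It is small, and $\sup\|U\|_X\lesssim\|U_0\|_X$. Two such solutions satisfy $\sup\|U-U'\|_{X_0}\lesssim\|U_0-U_0'\|_{X_0}$.*

*Proof.* On $[0,T]$, with $T\le1$, put
$$\|U\|_{\mathbb X_0}=\|U\|_{L^2Y_0}+\sup(\|p\|_0+\|\eta\|_1),\qquad\|U\|_{\mathbb X}=\|U\|_{L^\infty X\cap L^2Y}+\|U_t\|_{\mathbb X_0}.$$
Let $\iota=\|U_0\|_X$. Consider all $\hat U$ with $\hat U(0)=U_0$ and $\|\hat U\|_{\mathbb X}\le M\iota$; no mass constraint is imposed on $\hat U$. By weak compactness this set is complete in $\mathbb X_0$. It is nonempty for large $M$: take $\hat p=p_0$, $\hat\eta=e^{-t\Lambda}\eta_0$, and a trace-theorem lift of $u_0$.

Apply Lemma 3.1 with $m=m(\hat U)$, $r_2=R_2(\hat U)-\operatorname{grad}\hat p$ and $r_3=R_3(\hat U)$. Admissibility of $U_0$ is the compatibility condition. Use (8) with $U'=0$, and apply (7) to time differences. The resulting $(u,\eta)$ has $\mathbb X$-norm at most
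$$C\iota+C(M\iota+\sqrt T)M\iota .$$
Next solve $p_t+w(u,\eta)\cdot\nabla p=R_1(\hat p,u,\eta)$ with $p(0)=p_0$. By (5), $p$ obeys a bound of the same form. Choosing $M$ large, then $T$ and $\iota$ small, we obtain a self-map $\hat U\mapsto U$.

For the difference of two images, apply (10) with $i=0$, (6), (7), and $\|\dot m\,u_t\|_{\mathbb V^*}\lesssim\|\dot m\|_0\|u_t\|_1$. Then apply the $L^2$ transport estimate, using (6) and $\|\dot w\cdot\nabla p\|_0\lesssim\|\dot w\|_1\|p\|_2$. The map has Lipschitz constant $C(M\iota+\sqrt T)$ in $\mathbb X_0$, so it has a fixed point. This lies in $CX$ by (11) and the transport estimate.

The same difference estimate gives uniqueness and Lipschitz dependence. Finitely many iterations reach time $1$. ∎

## 4. Control of the high norm

**Proposition 4.1.** *For every small solution $U$ and every regular equilibrium $U_*$,*
$$\|U(t)-U_*\|_X^2\lesssim e^{-ct}\|U(0)-U_*\|_X^2+\int_0^te^{-c(t-s)}\|U(s)-U_*\|_{X_0}^2\,ds.\tag{13}$$

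*Proof.* In this proof $U=(p,u,\eta)$ denotes the difference from $U_*$. Put $D_t=\partial_t+w\cdot\nabla$ and
$$\mathcal R=\delta\|U\|_Y+\|U\|_{Y_1}+\|u_t\|_1 .$$
By (8) and $\|w\cdot\nabla p_*\|_2\lesssim\|u\|_2$,
$$D_tp+\beta\operatorname{div}u=r_1,\qquad Au+\operatorname{grad}p+\tau^*B\eta=r_2,\qquad\eta_t-\tau u=r_3,\tag{14}$$
where $\|r_1\|_2+\|r_2\|_{\mathbb W^1}+\|r_3\|_{5/2}\lesssim\mathcal R$. Commuting a smooth second-order operator with $D_t$ costs $O(\|w\|_3\|p\|_2)=O(\mathcal R)$ in $L^2$.

*Step 1: tangential derivatives.* Choose finitely many smooth vector fields $Z_i$ on $\bar D$ that are tangent to $\partial\Omega$. Require them to span $\mathbb R^3$ in $\Omega$ and, in a collar, to generate all fields tangent to the surfaces parallel to $\partial\Omega$. Let $\partial$ be any product $Z_iZ_j$. Then $\partial u\in\mathbb V$.

The triple $(\partial p,\partial u,\partial\eta)$ solves (14) with right sides of size $O(\mathcal R)$ in $L^2\times\mathbb V^*\times H^{1/2}$. For the first and third equations, simply differentiate. For the second, test with $\partial^*v$, where $v\in\mathbb V$ is smooth, and integrate by parts along the $Z_i$. No boundary terms arise. The commutators are bounded by $C(\|u\|_2+\|p\|_1+\|\eta\|_{5/2})\|v\|_1$, and $|\langle r_2,\partial^*v\rangle|\lesssim\|r_2\|_{\mathbb W^1}\|v\|_1$.

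Pair the three equations with $\beta^{-1}\partial p$, $\partial u$ and $B\partial\eta$. The coupling terms cancel, and
$$\frac d{dt}\Big(\int\beta^{-1}|\partial p|^2+\langle B\partial\eta,\partial\eta\rangle\Big)+c\|\partial u\|_1^2\lesssim\mathcal R\|U\|_Y .$$
Use Nečas' inequality in the second equation, and then test that equation with $\mathcal E\Lambda\partial\eta$. This gives
$$\|\partial p\|_0+\|\partial\eta\|_{3/2}\lesssim\|\partial u\|_1+\mathcal R .$$

*Step 2: normal derivatives.* Inside $\Omega$, the divergence of the second equation in (14) gives $\Delta p-\nu\Delta\operatorname{div}u=O(\mathcal R)$ in $L^2$. The Laplacian of the first then gives $D_t\Delta p+(\beta/\nu)\Delta p=O(\mathcal R)$. Hence
$$\frac d{dt}\|\Delta p\|_0^2+c\|\Delta p\|_0^2\lesssim\mathcal R\|U\|_Y .$$
Moreover,
$$\|p\|_2\lesssim\|\Delta p\|_0+\sum_\partial\|\partial p\|_0+\|p\|_1 .$$
Indeed, in a collar with normal variable $z$, the right side controls $\partial_z^2p$ and the tangential second derivatives. The mixed derivatives follow from $\|\partial_z\Lambda p\|_0\lesssim\|\partial_z^2p\|_0+\|\Lambda^2p\|_0$. This is the one-dimensional interpolation inequality applied to each tangential eigenmode. The same argument applies near $S$.

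Elliptic regularity gives $\|u\|_3\lesssim\|p\|_2+\|\eta\|_{7/2}+\mathcal R$. Let $\mathcal I$ be the sum of the differentiated quantities above and $\|p\|_0^2+\|\eta\|_0^2$. Using (9), we obtain
$$\mathcal I\asymp\|p\|_2^2+\|\eta\|_3^2,\qquad\mathcal I'+c\|U\|_Y^2\lesssim\mathcal R^2 .$$

*Step 3: the time derivative.* Admissibility and (7) give $\|u_t(s)\|_0+\|\eta_t(s)\|_1\lesssim\|U(s)\|_X$. Apply (10) with $i=1$ to (4). By (7) and (9), after absorbing a term of order $\delta^2$,
$$\int_s^t\|u_t\|_1^2\lesssim\|U(s)\|_X^2+\int_s^t\|u\|_2^2 .$$
Combine this with Step 2, (12), and $\|U\|_{Y_1}\le\varepsilon\|U\|_Y+C_\varepsilon\|U\|_{X_0}$. For $y=\|U\|_X^2$ and all $s\le t$, we find
$$y(t)+\int_s^ty\le C_0y(s)+C_0\int_s^t\|U\|_{X_0}^2 .$$
Multiply by $ce^{cs}$ with $c=1/C_0$, integrate over $s\in[0,t]$, and add the inequality for $s=0$. The terms $\int e^{cs}y$ cancel, leaving (13). ∎

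## 5. The potential energy

For small $\eta$, define the hydrostatic density $\rho_\eta$ in the deformed $j$-th domain by
$$e'(\rho_\eta)+\Phi=c_j(\eta).$$
Since $e''=P'/\rho>0$, the prescribed mass determines $c_j(\eta)$ by the implicit function theorem. Let $W(\eta)$ be the potential energy of $(\rho_\eta,\Gamma_\eta)$. Equality of the masses gives
$$V-W(\eta)=\int J\big[e(\rho)-e(\rho_\eta)-e'(\rho_\eta)(\rho-\rho_\eta)\big]\asymp\|\rho-\rho_\eta\|_0^2 .$$

We have $e(\rho_\eta)+\rho_\eta\Phi=c_j\rho_\eta-P(\rho_\eta)$ and $\partial_{c_j}P(\rho_\eta)=\rho_\eta$. So the variations of $c_j$ drop out of the first variation of $W$. Its $L^2(\Gamma)$-gradient is therefore
$$G(\eta)=\big([\![P(\rho_\eta)]\!]-\sigma\mathcal H\big)\,n\cdot\mathcal N .$$
For $s\geq 3$, the map $G:H^s\to H^{s-2}$ is smooth near $0$.

If $P$ and $\Phi$ are analytic, so are $c_j$, $W$ and $G$. Indeed, a volume integral over a deformed domain differs from the undeformed one by terms $\pm\int_\Gamma\int_0^\eta(\cdots)\,dz$, with integrands uniformly analytic in $(z,c_j)$. The area element is analytic in $(\eta,\nabla_\Gamma\eta)$.

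The Hessian $\mathcal L=G'(0)$ is self-adjoint. It equals $-\sigma\Delta_\Gamma$ plus a smooth potential plus a smoothing operator of finite rank. The second variation involves at most one derivative of each argument, with coefficients depending smoothly on $(\eta,\nabla_\Gamma\eta,c_j)$. Hence
$$\|G'(\eta)-\mathcal L\|_{H^1\to H^{-1}}\lesssim\|\eta\|_3 .\tag{15}$$

Let $K$ be the finite-dimensional span of the eigenfunctions of $\mathcal L$ with eigenvalue $\le0$. Give it the $L^2$ norm $|\cdot|$, and let $\Pi$ be the orthogonal projection onto it. On $K^\perp$, the form $\mathcal L$ is $H^1$-coercive. The implicit function theorem in $H^8$ gives $\psi(\xi)\in K^\perp$ with
$$(1-\Pi)G(\xi+\psi(\xi))=0,\qquad\psi(\xi)=O(|\xi|^2).$$
Define
$$\varphi(\xi)=W(\xi+\psi(\xi)),\qquad\text{so that}\qquad\nabla\varphi(\xi)=G(\xi+\psi(\xi))\in K .$$

For any state put $\xi=\Pi\eta$ and $\zeta=\eta-\xi-\psi(\xi)\in K^\perp$. Taylor's formula and (15) give
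$$W(\eta)-\varphi(\xi)\asymp\langle G(\eta),\zeta\rangle\asymp\|\zeta\|_1^2,\qquad\|G(\eta)-\nabla\varphi(\xi)\|_{-1}\lesssim\|\zeta\|_1 .\tag{16}$$
Let $\bar U(\xi)$ be the state at rest with shape $\xi+\psi(\xi)$ and hydrostatic density. Then
$$Q:=E-\varphi(\xi)\asymp\|u\|_0^2+\|\rho-\rho_\eta\|_0^2+\|\zeta\|_1^2,\qquad\|U-\bar U(\xi)\|_{X_0}^2\lesssim Q.\tag{17}$$
Thus **the equilibrium is a local minimizer if and only if $\varphi\ge0$ near $0$**. If $\xi$ is small and $\nabla\varphi(\xi)=0$, then $\bar U(\xi)$ is a regular equilibrium.

**Lemma 5.1.** *Fix $\varepsilon>0$. For each small $\xi$ there is an admissible state $\bar U(\xi)+(0,u_0,0)$ with*
$$\|u_0\|_2\le C_\varepsilon|\nabla\varphi(\xi)|,\qquad Q\le\varepsilon|\nabla\varphi(\xi)|^2 .$$
*If the equilibrium is not a local minimizer, admissible states with $E<0$ accumulate at $0$.*

*Proof.* Let $\eta=\xi+\psi(\xi)$ and $\gamma=[\![P(\rho_\eta)]\!]-\sigma\mathcal H$. Since $G(\eta)\in K$, we have $\|\gamma\|_{C^2}\lesssim|\nabla\varphi(\xi)|$. Let $z$ be the signed distance to $\Gamma_\eta$. Extend $\gamma$ and the unit normal $n_\eta$ constantly along normals. Put
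$$u_0=-\nu^{-1}\gamma\,z\,\chi(z/h)\,n_\eta\quad\text{for }z<0,\qquad u_0=0\quad\text{for }z\geq0 .$$
Then $[\![\mathbb Su_0]\!]n_\eta=\gamma n_\eta$, which is the stress condition. The kinetic energy is $O(h^3|\nabla\varphi(\xi)|^2)$. Choose $h$ small.

Now suppose $\varphi(\xi)<0$. For a small fixed $s>0$, the point $\xi'=\xi-s\nabla\varphi(\xi)$ satisfies
$$\varphi(\xi')<-\tfrac s2|\nabla\varphi(\xi)|^2\le-\tfrac s8|\nabla\varphi(\xi')|^2 .$$
Apply the first part at $\xi'$ with $\varepsilon=s/8$. ∎

## 6. Dissipation controls the gradient

**Proposition 6.1.** *Let $U$ be a small solution on $I=[t,t+1]$, and let $d=(E(t)-E(t+1))^{1/2}$. Then*
$$\int_I|\xi_t|+\sup_I\big(\sqrt Q+|\nabla\varphi(\xi)|\big)\lesssim d.\tag{18}$$

*Proof.* By (2) and Korn's inequality, $d\asymp\|u\|_{L^2(I;H^1)}$. So (9) bounds the first term.

Fix a translate $\omega\in C_c^\infty(I)$ of a given cutoff with $\int\omega^2=1$. Test (3) with $\omega^2v$, where $v$ may depend on time, and integrate the $u_t$ term by parts in time. Since $\|m_t\|_0$ and $\|w\|_{L^\infty}$ are bounded,
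$$\Big|\int_I\omega^2\mathcal F(v)\Big|\lesssim d\,\big(\|\omega v\|_{L^2H^1}+\|v_t\|_{L^2L^{3/2}}\big).\tag{19}$$

*Step 1: the density.* Let $q=e'(\rho)+\Phi\circ\Theta$. For a fixed $v_0\in H_0^1(\Omega_j)^3$, take $v=m^{-1}(\nabla\Theta)v_0$. Then $\mathcal F(v)=\int\nabla q\cdot v_0$. By (9), $\|v\|_1+\|v_t\|_{L^{3/2}}\lesssim\|v_0\|_1$. Thus (19) gives
$$\Big\|\nabla\int_I\omega^2q\Big\|_{H^{-1}(\Omega_j)}\lesssim d .$$
By Nečas' inequality, $\int_I\omega^2q$ is within $Cd$ of a constant in $L^2(\Omega_j)$. By (9), so is $q(s)$ for every $s\in I$.

Now $\rho-\rho_\eta$ equals $q-c_j(\eta)$ times a function bounded above and below by positive constants. Also $\int_{\Omega_j}J(\rho-\rho_\eta)=0$. The constant is therefore within $Cd$ of $c_j(\eta(s))$, and
$$\sup_I\|\rho-\rho_\eta\|_0\lesssim d.\tag{20}$$

*Step 2: the shape.* Replace $\rho$ by $\rho_\eta$ in $\mathcal F$ and integrate by parts. The volume terms cancel, so by (20),
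$$\mathcal F(\mathcal E\phi)=\langle G(\eta),\phi\rangle+O(d\|\phi\|_{1/2}).\tag{21}$$
First take $\phi=\zeta(s)$, for which $\|\zeta_t\|_0\lesssim\|u\|_1$. Then (16), (19) and (21) give
$$\|\omega\zeta\|_{L^2H^1}^2\lesssim d\|\omega\zeta\|_{L^2H^1}+d^2 .$$
Hence $\|\omega\zeta\|_{L^2H^1}\lesssim d$. With (17) and (20), this yields $\int_I\omega^2Q\lesssim d^2$.

Next take $\phi\in K$ independent of time. The same inequalities give $|\int_I\omega^2\nabla\varphi(\xi)|\lesssim d$. Since $\xi$ varies by $O(d)$ on $I$, we get $\sup_I|\nabla\varphi(\xi)|\lesssim d$.

Both $E$ and $\varphi(\xi)$ therefore vary by $O(d^2)$ on $I$. So does their difference $Q$, which proves (18). ∎

## 7. Proof of Theorem 1

For analytic $\varphi$, Łojasiewicz's inequality [13] gives $\vartheta\in(0,\frac12]$ with
$$|\varphi(\xi)|^{1-\vartheta}\lesssim|\nabla\varphi(\xi)|\quad\text{near }0.\tag{22}$$
This is the only use of analyticity. **The proof applies to smooth data whenever (22) holds.** Shrink $\delta$ and $\delta_1$ so that (22) applies to all small solutions.

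For a small solution write $E_k=E(k)$ and $d_k^2=E_k-E_{k+1}$. Since $E=Q+\varphi(\xi)$, (18) and (22) give
$$|E(s)|^{1-\vartheta}\lesssim d_k\qquad(k\le s\le k+1).\tag{23}$$
If $d_k=0$, then $E=0$ on that interval. Otherwise (23) implies
$$d_k\lesssim\int_{E_{k+1}}^{E_k}|y|^{\vartheta-1}dy,\qquad 1\lesssim\int_{E_{k+1}}^{E_k}|y|^{2\vartheta-2}dy.\tag{24}$$

Sum the first inequality, treating a final fractional interval by (2) and (9). This gives
$$|\xi(t)-\xi(0)|\lesssim|E(0)|^\vartheta+|E(t)|^\vartheta .$$
For $t\ge1$, (18) gives $Q(t)\lesssim|E(0)|+|E(t)|$. For $t\le1$, (13) and Gronwall's lemma give $\|U(t)\|_X\lesssim\|U_0\|_X$. Since $E$ is monotone and $|E(0)|\lesssim\|U_0\|_X^2$, (17) and (13) yield
$$\|U(t)\|_X\le C\big(\|U_0\|_X^{2\vartheta}+|E(t)|^\vartheta\big).\tag{25}$$

**(a)** After shrinking $\delta$, we have $0\le E(t)\le E(0)$. By (25) and Proposition 3.2, small data give global solutions with the stated bound.

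Summing the second inequality in (24) gives $E_k\lesssim k^{-1/(1-2\vartheta)}$, or exponential decay if $\vartheta=\frac12$. The first gives $\sum_{l\ge k}d_l\lesssim E_k^\vartheta$. By (18), $\xi(t)$ converges to a critical point $\xi_\infty$ of $\varphi$, and
$$\|U(t)-\bar U(\xi_\infty)\|_{X_0}\lesssim E_{\lfloor t\rfloor}^\vartheta .$$
Proposition 4.1 with $U_*=\bar U(\xi_\infty)$ gives the stated convergence in $X$.

**(b)** By Lemma 5.1, there are admissible $U_0^i\to0$ with $E^i(0)<0$. Fix $\varepsilon>0$ with $C\varepsilon^\vartheta<\delta_1/2$, where $C$ is the constant in (25). For large $i$, the solution $U^i$ stays in the ball of radius $\delta_1$ as long as $E^i\ge-\varepsilon$. By (24), it reaches $E^i=-\varepsilon$ at a time
$$t_i\lesssim1+\int_{|E^i(0)|}^{\varepsilon}y^{2\vartheta-2}dy.\tag{26}$$
Proposition 3.2 shows that $t_i\to\infty$.

The embedding $X\subset X_0$ is compact. Along a diagonal subsequence, $U^i(t_i-k)$ converges weakly in $X$ and strongly in $X_0$ for every $k\in\mathbb N$. By interpolation, the masses, the energy and admissibility pass to the limit. By Lipschitz dependence, the solutions issuing from these limits fit together into a solution $U$ on $(-\infty,0]$, and $U^i(t_i+t)\rightharpoonup U(t)$ for each $t$.

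This solution satisfies $E(0)=-\varepsilon$ and $-\varepsilon\le E\le0$. By (25),
$$\|U(t)\|_X\le C|E(t)|^\vartheta .$$
Since $E$ is bounded and monotone, $d_k\to0$ as $k\to-\infty$. By (23), $E(t)\to0$, and so $U(t)\to0$ in $X$. Finally, $\varphi(\xi(0))\le-\varepsilon$ shows that $\eta(0)\ne0$. ∎

## 8. The two-layer problem

### 8.1. The reduced energy

In this section $\langle f\rangle$ is the mean over $\mathbb T^2$. Extend the profiles $\bar P_\pm(x_3)$ slightly by the equation $\bar P'=-g\bar\rho$, and let $P_0=\bar P_\pm(0)$. Hydrostatic pressures are vertical shifts $\bar P_\pm(x_3-s_\pm)$. The constants $s_\pm$ are fixed by the mass constraints
$$
\begin{aligned}
\bar P_-(-\ell_--s_-)-\langle\bar P_-(\eta_--s_-)\rangle&=\bar P_-(-\ell_-)-P_0,\\
\langle\bar P_+(\eta_--s_+)\rangle-\langle\bar P_+(\ell_++\eta_+-s_+)\rangle&=P_0 .
\end{aligned}\tag{27}
$$
The gradient of $W$ is
$$
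\begin{aligned}
G_+&=-\bar P_+(\ell_++\eta_+-s_+)-\sigma_+\mathcal H(\eta_+),\\
G_-&=\bar P_+(\eta_--s_+)-\bar P_-(\eta_--s_-)-\sigma_-\mathcal H(\eta_-).
\end{aligned}\tag{28}
$$

Let $\rho_\pm=\bar\rho_\pm(0)$. Let $\rho_{\rm t}<\rho_+$ and $\rho_{\rm b}>\rho_-$ be the densities at the top and bottom. Linearizing (27) and (28), we find that $\mathcal L$ acts on mean-zero pairs by
$$\mathcal L\eta=\big((-\sigma_+\Delta+g\rho_{\rm t})\eta_+,\ (-\sigma_-\Delta-g[\![\bar\rho]\!])\eta_-\big).$$
On constant pairs, its quadratic form per unit area is
$$g\,\frac{\rho_{\rm t}\rho_+}{\rho_+-\rho_{\rm t}}(\eta_+-\eta_-)^2+g\,\frac{\rho_-\rho_{\rm b}}{\rho_{\rm b}-\rho_-}\,\eta_-^2,\tag{29}$$
which is positive definite.

Thus, at $\sigma_-=\sigma_c$, we have $\mathcal L\ge0$. The space $K$ consists of the pairs $(0,\xi)$ where, up to translation,
$$\xi=r_1\cos k_0x_1+r_2\cos k_0x_2,\qquad\text{with }r_2=0\text{ if }L_1>L_2 .$$

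**Lemma 8.1.** *At $\sigma_-=\sigma_c$, we have $\varphi=\varphi_4+O(|\xi|^5)$, where*
$$\varphi_4=\frac{g|\mathbb T^2|}{64}\Big[\kappa_1(r_1^2-r_2^2)^2+2\kappa_2r_1^2r_2^2\Big].$$

*Proof.* Let $\eta=\xi+\psi(\xi)$. Since $G(\eta)\in K$, both $G_\pm$ have mean zero. With $y_\pm=\eta_--s_\pm$, (27) and (28) give $\langle\bar P_\pm(y_\pm)\rangle=P_0$. On each side,
$$\bar P(y)=P_0-g\big(\bar\rho y+\tfrac12\bar\rho'y^2+\tfrac16\bar\rho''y^3\big)+O(y^4),$$
with coefficients evaluated at the interface. Hence
$$y_\pm=\xi+\phi-\frac{\bar\rho_\pm'}{2\bar\rho_\pm}\langle\xi^2\rangle+O(|\xi|^3),$$
where $\phi\perp K$ is quadratic in $\xi$ and has mean zero.

Since $\xi^2\perp K$, the quadratic part of $(1-\Pi)G=0$ reads
$$[\![\bar\rho]\!](-k_0^{-2}\Delta-1)\phi=\tfrac12[\![\bar\rho']\!](\xi^2-\langle\xi^2\rangle).$$
Its solution is
$$\phi=\frac{[\![\bar\rho']\!]}{[\![\bar\rho]\!]}\Big(\frac{r_1^2\cos2k_0x_1+r_2^2\cos2k_0x_2}{12}+r_1r_2\cos k_0x_1\cos k_0x_2\Big).$$

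Pair $G_-$ with $\xi$. The linear terms vanish, as does $\langle\xi^3\rangle$. Using $\mathcal H(\eta)=\Delta\eta-\frac12\operatorname{div}(|\nabla\eta|^2\nabla\eta)+\cdots$, we obtain
$$\frac{\langle G_-\xi\rangle}g=-[\![\bar\rho']\!]\langle\xi^2\phi\rangle+\tfrac12[\![\bar\rho'^2/\bar\rho]\!]\langle\xi^2\rangle^2-\tfrac16[\![\bar\rho'']\!]\langle\xi^4\rangle-\frac{[\![\bar\rho]\!]}{2k_0^2}\langle|\nabla\xi|^4\rangle+O(|\xi|^5).$$
With $I_1=r_1^4+r_2^4$ and $I_2=r_1^2r_2^2$, the averages are
$$\langle\xi^2\phi\rangle=\frac{[\![\bar\rho']\!]}{[\![\bar\rho]\!]}\Big(\frac{I_1}{48}+\frac{I_2}2\Big),\qquad\langle\xi^2\rangle^2=\frac{I_1}4+\frac{I_2}2,$$
$$\langle\xi^4\rangle=\frac{3I_1}8+\frac{3I_2}2,\qquad\langle|\nabla\xi|^4\rangle=k_0^4\Big(\frac{3I_1}8+\frac{I_2}2\Big).$$
Therefore
$$\xi\cdot\nabla\varphi=|\mathbb T^2|\langle G_-\xi\rangle=\frac{g|\mathbb T^2|}{16}\big[\kappa_1I_1+2(\kappa_2-\kappa_1)I_2\big]+O(|\xi|^5).$$
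Integration along rays finishes the proof. ∎

### 8.2. Proof of Theorem 2

The form $\varphi_4$ has no nonzero critical point. If exactly one $r_i$ vanishes, this follows from $\kappa_1\ne0$. If neither does, the sum of its derivatives in $r_1^2$ and $r_2^2$ is a nonzero multiple of $\kappa_2(r_1^2+r_2^2)$.

Hence $|\nabla\varphi|\asymp|\xi|^3$, and (22) holds with $\vartheta=\frac14$. The function $\varphi$ has a local minimum at $0$ exactly when $\kappa>0$. By §7, we get stability with decay $O(t^{-1/2})$ to $0$ if $\kappa>0$, and instability if $\kappa<0$.

It remains to prove the sharp time scales. The argument is a slow–fast alternative in the spirit of [21]. Put $a_k=\sqrt{Q(k)}$ and $z_k=|\xi(k)|$. By (18),
$$d_k^2=a_k^2-a_{k+1}^2+\varphi(\xi(k))-\varphi(\xi(k+1))\le a_k^2-a_{k+1}^2+Cd_k(z_k+d_k)^3 .$$
Thus $a_{k+1}^2+\frac12d_k^2\le a_k^2+Cz_k^6$. Since $a_k\lesssim d_k$, there is $\lambda<1$ with
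$$a_{k+1}\le\lambda a_k+C_1z_k^3,\qquad|z_{k+1}-z_k|\lesssim d_k\lesssim a_k+z_k^3.\tag{30}$$

**(a)** Let $M=2C_1/(1-\lambda)$. Suppose first that $a_k\ge Mz_k^3$ for all $k$. Then $a_{k+1}\le\frac{1+\lambda}2a_k$, so $a_k$ and $z_k$ decay exponentially. By (30), (18), (17) and (13), so does $\|U(t)\|_X$.

Suppose instead that $a_k<Mz_k^3$ for some $k$. Then $z_{k+1}\ge z_k-Cz_k^3$. For small data it follows that
$$a_{k+1}\le\tfrac{1+\lambda}2Mz_k^3<Mz_{k+1}^3 .$$
The condition therefore persists, and $z_{k+1}^{-2}\le z_k^{-2}+C$ from then on. Hence $\|\eta_-(t)\|_0\ge|\xi(t)|\gtrsim t^{-1/2}$ for large $t$. The condition $a_0<Mz_0^3$ is open, and Lemma 5.1 supplies arbitrarily small data satisfying it.

**(b)** Summing (30) gives
$$a_N+z_N\lesssim\iota+\sum_{k<N}z_k^3 .$$
By induction, with (13) and Proposition 3.2 for continuation, $\|U(t)\|_X\lesssim\iota$ for $t\le c\iota^{-2}$.

Conversely, choose $\xi_0$ with $\varphi_4(\xi_0)<0$. Apply Lemma 5.1 at a small fixed multiple of $\iota\xi_0$. This gives $\|U_0\|_X\le\iota$ and $E(0)\le-c\iota^4$. By (26), the energy reaches $-\varepsilon$ by time $C\iota^{-2}$. At that time $\|\eta_-\|_0\ge|\xi|\gtrsim\varepsilon^{1/4}$. ∎

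### 8.3. Proof of Theorem 3

The flat state is an equilibrium for every $\sigma_-$. For small $\epsilon\geq 0$, the space $K$ is unchanged and $\mathcal L$ is uniformly coercive on $K^\perp$. All constants in §§2–6 are therefore uniform in $\epsilon$. The reduced energy is jointly analytic in $(\epsilon,\xi)$, and
$$\varphi_\epsilon(\xi)=-\tfrac12\epsilon k_0^2|\xi|^2+\varphi_4(\xi)+O(|\xi|^5+\epsilon|\xi|^3).\tag{31}$$
Since $\kappa>0$, the inequality $E(t)\le E(0)$ gives $Q+|\xi|^4\lesssim\|U_0\|_X^2+\epsilon^2$. Now (17), (13) and Proposition 3.2 give global existence and the stated bound.

The energy decreases to a limit $E_\infty$, so $d_k\to0$. Choose $k_i$ with $\xi(k_i)\to\xi_*$. By (18), $\nabla\varphi_\epsilon(\xi_*)=0$ and $\varphi_\epsilon(\xi_*)=E_\infty$. Apply Łojasiewicz's inequality at $\xi_*$, with exponent $\vartheta_*$. As in (24),
$$d_k\le C_*\big[(E_k-E_\infty)^{\vartheta_*}-(E_{k+1}-E_\infty)^{\vartheta_*}\big]$$
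for large $k$, as long as $\xi(k)$ lies in a fixed neighbourhood of $\xi_*$. Summing from a large $k_i$ and using (18), we see that $\xi$ never leaves that neighbourhood and has finite length. Hence $\xi(t)\to\xi_*$. By (13), $U(t)\to\bar U(\xi_*)$ in $X$.

If $E(0)<0$, then $\xi_*\ne0$. Such data accumulate at $0$ by (31) and Lemma 5.1. For $\xi_*\ne0$, the identity $\xi_*\cdot\nabla\varphi_\epsilon(\xi_*)=0$ gives
$$4\varphi_4(\xi_*)=\epsilon k_0^2|\xi_*|^2\big(1+O(|\xi_*|)\big).$$
So $|\xi_*|\asymp\sqrt\epsilon$. If $L_1>L_2$, this reads $r_1^2=\frac{8k_0^2\epsilon}{g\kappa_1}(1+O(\sqrt\epsilon))$. Since $\psi(\xi_*)=O(\epsilon)$, the formula for $\eta_-$ follows. ∎

### 8.4. Proof of Theorem 4

The hypothesis says that $[\![\bar\rho']\!]=-g\bar\rho(0)[\![1/P']\!]\ne0$. Formulas (9), (19)–(21) and (27)–(29) do not require $\sigma>0$.

*Step 1: no solution with $E(0)<0$ stays small.* Suppose one does. Its energy is bounded below, so $d_k\to0$. By (20), $\|\rho-\rho_\eta\|_0\to0$.

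On $[k,k+1]$, the function $G(\eta)$ varies by $O(d_k)$ in $L^2$. Using (19) and (21) with a fixed smooth $\phi$, we conclude that $G(\eta(t))\rightharpoonup0$. Choose times tending to infinity along which $\|u\|_0\to0$ and $\eta\to\eta^*$ in $C^1$. Then
$$G(\eta^*)=0,\qquad W(\eta^*)=\lim E<0 .$$

By (28), $\eta_+^*$ is constant. The function $z\mapsto\bar P_+(z-s_+)-\bar P_-(z-s_-)$ has second derivative close to $-g[\![\bar\rho']\!]\ne0$, so it has at most two small zeros. Hence the continuous function $\eta_-^*$ is also constant. By (29), the only small constant critical point of $W$ is $0$. This contradicts $W(\eta^*)<0$.

*Step 2: data with negative energy.* Choose a smooth mean-zero $\phi$ with $[\![\bar\rho']\!]\langle\phi^3\rangle>0$. By (29) and the implicit function theorem, we may add constants of size $O(\iota^2)$ to $(\eta_+,\eta_-)=(0,\iota\phi)$ so that $\langle G_\pm\rangle=0$. Then
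$$G_+=0,\qquad G_-=-\tfrac g2[\![\bar\rho']\!]\iota^2(\phi^2-\langle\phi^2\rangle)+O(\iota^3).$$
Since $dW/d\iota=\int G_-\phi$, we get $W\le-c\iota^3$ for small $\iota>0$.

Take the density $\rho_\eta$. Take $u_0$ supported in the lower fluid near the interface and vanishing on it. All compatibility conditions at the top and bottom then hold.

At the interface, compatibility means that the formal material time derivatives of the velocity jump and of the stress jump vanish. Let $\mathbb A=\mu I+(\nu-\mu)n_\eta\otimes n_\eta$, which is invertible. On the lower side:

- the $j$-th derivative of the velocity has leading part $(\rho^{-1}\mathbb A)^j\partial_n^{2j}u_0$;
- the $j$-th derivative of the traction has leading part $\mathbb A(\rho^{-1}\mathbb A)^j\partial_n^{2j+1}u_0$.

All other terms contain fewer normal derivatives of $u_0$. The conditions therefore determine $\partial_nu_0,\partial_n^2u_0,\dots$ successively, up to any prescribed order.

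The first condition gives $\partial_nu_0=O(\iota^2)$. Because the density is hydrostatic, each later condition is a polynomial in derivatives of $u_0$ with no constant term. So all these normal derivatives are $O(\iota^2)$ in every $C^k$.

Let $u_0$ be the corresponding finite Taylor polynomial in the normal variable, multiplied by a cutoff. The data are $O(\iota)$ in every Sobolev norm, and
$$E(0)\le-c\iota^3+C\iota^4<0 .$$
Step 1 completes the proof. ∎

Theorem 4 asserts instability in the norm of $X$. It does not treat the further degenerate case in which the sound speeds also agree at the interface.
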